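\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,times,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setlist{noitemsep,topsep=2pt}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\gm}{{\mathbf G}_m}
\newcommand{\Sing}{\operatorname{Sing}^{\aone}\!}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PGL}{\mathrm{PGL}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sT}{{\mathscr T}}
\newcommand{\one}{{\mathbf 1}}

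\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{defnintro}[thmintro]{Definition}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{{\bf Affine representability in $\aone$-homotopy theory without isotropy:\\ positive and mixed characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\aone$-homotopy classes of maps from a smooth affine scheme to $BG$ are Nisnevich locally trivial $G$-torsors up to concordance. This holds for every affine algebraic group over every field, and for every reductive group scheme over a Dedekind domain, a valuation ring or an unramified regular local ring. The analogue for \'etale torsors under reductive groups holds over $\mathbb Z$ and in large characteristic, but fails in every odd characteristic.
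\end{abstract}

\section{Introduction/Statement of Results}
Suppose $R$ is a commutative ring and $G$ is an affine $R$-group scheme. We consider $G$-torsors up to the following relation.

\begin{defnintro}
Let $\tau$ be the Nisnevich or the \'etale topology. Two classes in $H^1_\tau(X,G)$ are \emph{concordant}, written $\sim$, if they are the restrictions to $X\times0$ and $X\times1$ of one class in $H^1_\tau(X\times\aone,G)$.
\end{defnintro}

Let $[-,-]_{\aone}$ denote morphisms in the $\aone$-homotopy category over $R$ \cite{MV}. A simplicial presheaf $\mathscr F$ is \emph{$\aone$-naive} if the map from $\Sing\mathscr F$ to the motivic localization of $\mathscr F$ is a weak equivalence on every smooth affine $R$-scheme \cite[Definition 2.1.1]{AHWII}. Our main result is the following.

\begin{thmintro}\label{thmintro:main}
Assume that one of the following holds:
\begin{enumerate}
\item $R$ is a field and $G$ is an affine group scheme of finite type;
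\item every local ring of $R$ is ind-smooth over a valuation ring, and $G$ is a reductive $R$-group scheme.
\end{enumerate}
Then $B_{\Nis}G$ is $\aone$-naive. For every smooth affine $R$-scheme $X$, concordance is an equivalence relation, and there is a bijection, functorial in $X$,
\[
H^1_{\Nis}(X,G)/\!\sim\ \ \cong\ [X,BG]_{\aone}.
\]
\end{thmintro}

The rings in (2) include all smooth algebras over Dedekind or Pr\"ufer domains. By Popescu's theorem, they also include regular rings containing a field and unramified regular local rings.

Asok, Hoyois and Wendt proved that $H^1_{\Nis}(X,G)\cong[X,BG]_{\aone}$ when $R$ is a field and $G$ is reductive and totally isotropic, meaning that every almost simple factor of the derived group contains $\gm$ \cite[Theorem 2]{AHWIII}. They deduced this from the $\aone$-invariance of $H^1_{\Nis}(-,G)$ on smooth affine schemes, which forces concordant torsors to be isomorphic. For totally isotropic groups, $\aone$-invariance has since been extended to regular rings containing a field by Stavrova and \v{C}esnavi\v{c}ius \cite{Stavrova,Ces}, to Pr\"ufer bases by Guo and Liu \cite{GL}, and to rings geometrically regular over a Dedekind ring by Liu \cite[Theorem 1.16]{Liu}.

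That approach stops at isotropic groups. Parimala gave a counterexample to $\aone$-invariance \cite{Parimala}, and Balwe and Sawant showed that over an infinite perfect field it fails for every reductive group that is not totally isotropic \cite{BS}. For general reductive groups, the sheaves of $\aone$-connected components of $G$ and $B_{\et}G$ are studied in \cite{BHS,EKW}. Theorem~\ref{thmintro:main} describes the whole space of maps from $X$ to $BG$, with no isotropy hypothesis.

The proof rests on a criterion valid over any ring, Theorem~\ref{thm:criterion}: it is enough that torsors on $X\times\aone$ be trivial \emph{\'etale locally on $X$}. The criterion also applies to \'etale torsors.

\begin{thmintro}\label{thmintro:etale}
Let $R$ and $G$ be as in Theorem~\ref{thmintro:main}(2). Assume that at each generic point of $\Spec R$ the characteristic is $0$ or does not divide the order of the absolute Weyl group of $G$. Then $B_{\et}G$ is $\aone$-naive, and $H^1_{\et}(X,G)/\!\sim\ \cong[X,B_{\et}G]_{\aone}$ for every smooth affine $R$-scheme $X$.
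\end{thmintro}

Over $\mathbb Z$, then, no prime has to be inverted. One might expect the same statement over every field, but it is false.

\begin{thmintro}\label{thmintro:counterexample}
Let $k$ be a field of odd characteristic $p$, let $k'/k$ be a quadratic field extension, and let $\PU_n$ be the projective unitary group of the standard hermitian form on $k'^n$. Then $B_{\et}\PU_n$ is $\aone$-naive if and only if $p\nmid n$. If $p\mid n$, then for some smooth affine $k$-scheme $X$ the map
\[
\pi_0(\Sing B_{\et}\PU_n(X))\longrightarrow[X,B_{\et}\PU_n]_{\aone}
\]
is not bijective.
\end{thmintro}

Theorem~\ref{thmintro:main} also removes the isotropy and reductivity hypotheses on the stabilizer from \cite[Theorems 4 and 2.7]{AHWIII}.

\begin{thmintro}\label{thmintro:homogeneous}
Let $G$ be a totally isotropic reductive group over a field, and let $H$ be a closed subgroup such that $G\to G/H$ has sections Nisnevich locally. Then $G/H$ is $\aone$-naive. This applies to every parabolic subgroup $H$.
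\end{thmintro}

\begin{remintro}
We do not prove Theorem~\ref{thmintro:main} over all rings. For a general regular ring, Theorem~\ref{thm:criterion} reduces it to the Bass--Quillen conjecture for Nisnevich locally trivial torsors under split groups over strictly henselian regular rings. Over singular rings the hypothesis of that criterion can fail. We also leave the \'etale statement undecided for some groups in small characteristic, such as $\PGL_p$ in characteristic $p$.
\end{remintro}

\subsubsection*{Notation/Preliminaries}
We use the following conventions.
\begin{itemize}
\item $\Sm_R$ is the category of finitely presented smooth $R$-schemes, and $\Sing\mathscr F(X)$ is the realization of $\mathscr F(X\times\Delta^\bullet)$.
\item Reductive group schemes have connected fibers. Torsors are right torsors, and $\one$ is the trivial one.
\item Unions and intersections of closed subschemes are scheme-theoretic.
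\item A \emph{path} over a ring $A$ is a torsor $h$ over $A[t]$. For $a$ in an $A$-algebra, $h(a)$ is its pullback along $t\mapsto a$. The path is \emph{potentially trivial} if it is trivial over $B[t]$ for some faithfully flat \'etale $A$-algebra $B$.
\item A group scheme over a ring is \emph{eligible} if it is reductive, or is the base change of a smooth affine group over a field.
\end{itemize}
We will use three known results.
\begin{enumerate}[label=(T\arabic*)]
\item A generically trivial torsor under a smooth group over a field $k$, on a smooth $k$-scheme, is Zariski locally trivial \cite[Theorem 1.1.1]{BCS}.
\item Let $G$ be a smooth affine group over a field $k$ such that $G^0$ has no nontrivial split unipotent normal subgroup. A $G$-torsor on $\pone_k$ that is trivial at a $k$-point is induced from $\O(1)$ by a cocharacter \cite[Theorem 1.3.1]{BCS}.
\item Let $A$ be semilocal. If a torsor on $\pone_A$ under an eligible $A$-group is trivial along one of two disjoint sections, then it is trivial along the other. For reductive groups this is due to Panin--Stavrova and \v{C}esnavi\v{c}ius--Fedorov \cite[Theorem 3.5]{CF}. The other case is \cite[Theorem 1.5.1]{BCS}.
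\end{enumerate}

\section{Proofs}
\subsection{Torsors on the affine and projective lines}
In this subsection $A$ is any ring, and torsors are taken under a smooth affine $A$-group scheme $\cG$.

\subsubsection*{Patching and dilation}
The next lemma is known. Parts (2)--(4) go back to Quillen \cite{Quillen}; for their derivation from (1), compare \cite[\S3]{Liu}.

\begin{lem}\label{lem:patching}
Let $c\in A$.
\begin{enumerate}
\item The groupoid of torsors, as a functor on $A$-algebras, preserves filtered colimits. It also preserves fiber products $B_1\times_{B_0}B_2$ in which $B_1\to B_0$ is surjective.
\item Let $P$ be a torsor over $A$, and let $h$ be a path over $A_c$ with an isomorphism $h(0)\cong P_c$. For $N\gg0$, the path $h(c^Nt)$ and this isomorphism extend to a path $h'$ over $A$ and an isomorphism $h'(0)\cong P$.
\item Let $h,h'$ be paths over $A$. For $N\gg0$, given compatible isomorphisms between them over $A_c[t]$ and over $t=0$ extend to an isomorphism $h(c^Nt)\cong h'(c^Nt)$.
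\item A path that is trivial over every local ring of $A$ is pulled back from $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from finite presentation and from Milnor patching \cite[Th\'eor\`eme 2.2]{Ferrand}, \cite[Proposition 3.1]{Liu}. Parts (2) and (3) follow from (1), because the colimit of $A[t]\to A[t]\to\cdots$ along $t\mapsto ct$ is $A_c[t]\times_{A_c}A$. For (4), the elements $b\in A$ such that $h(a+bt)\cong h(a)$ over $A[a,t]$ form an ideal. By (3) it lies in no maximal ideal, so it contains $1$.
\end{proof}

\subsubsection*{From $\aone$ to $\pone$}
Let $y$ be the coordinate on $\pone$. A \emph{$\pone$-path} over $A$ from $P$ to $Q$ is a torsor $\beta$ on $\pone_A$, with isomorphisms $\beta(0)\cong P$ and $\beta(1)\cong Q$, that admits a contraction. By a \emph{contraction} we mean a torsor on $\pone_{A[\lambda]}$ which is isomorphic to $\beta$ over $\lambda=1$, and to the pullback of $P$ over each of $\lambda=0$ and $y=0$.

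The following proposition produces such paths. We substitute for $t$ a rational function whose poles lie along an \'etale cover that trivializes $h$. Dilation is used in a related way to complete torsors over $\pone$ in \cite[\S3]{Liu}.

\begin{prop}\label{prop:poles}
If $h$ is a potentially trivial path over $A$, then there is a finite chain of $\pone$-paths from $h(0)$ to $h(1)$.
\end{prop}

\begin{proof}
Fix a maximal ideal $\mathfrak m$ with residue field $\kappa$. We will find $c\notin\mathfrak m$ such that, for all $a,t\in A$, there is a $\pone$-path from $h(a)$ to $h(a+ct)$. This suffices, since the elements $c$ so obtained generate the unit ideal.

The path $h$ is trivial over a standard \'etale algebra $B=(A[y]/q)_g$, with $q$ monic, that has a point $w$ over $\mathfrak m$. We may assume $q(0)\notin\mathfrak m$, as follows. Enlarge $B$ so that $\kappa(w)/\kappa$ has a primitive element $\theta\neq0,1$. Choose an element of $A[y]/q$ that reduces to $\theta$ on the factor $\kappa(w)$ of $\kappa[y]/q$ and to $1$ on the complementary factor. Its characteristic polynomial $q_1$ satisfies $q_1(0)\notin\mathfrak m$. The finite map $\Spec A[y]/q\to\Spec A[y]/q_1$ is \'etale at $w$ with trivial residue extension, and $w$ is alone in its fiber. It is therefore an isomorphism over a neighborhood of the image of $w$, and we may use $q_1$ in place of $q$.

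The closed subscheme $\Spec B=\{q=0\}$ of $\Spec A[y]_g$ has a Nisnevich neighborhood $V$ that is open in $\Spec B[y]$. Let $\phi(t)$ be a section of $h$ over $B[t]$, and treat $a$ as a variable. Use $\phi(a+t/q)$ to glue $h(a+t/q)$ on $\{q\neq0\}$ to the trivial torsor over $V$. This gives a path $\sH(t)$ over $A[a,y]_g$. Since $\phi(a+t)$ is defined on all of $V$, we have $\sH(qt)\cong h(a+t)$. By Lemma~\ref{lem:patching}(2) and (3), there are an integer $N$ and a torsor $\sH'(a,y,t)$ over $A[a,y,t]$ with
\begin{equation}\label{eq:pole}
\sH'(a,y,qt)\cong h(a+g^Nt).
\end{equation}

In $\kappa[y]$, the greatest common divisor of $g^N$ and $q$ has degree less than $\deg q$ and does not vanish at $0$. We can therefore find $b,\ell,r\in A[y]$ with
\[
g^Nb=\ell q+r,\qquad \deg r<\deg q,\qquad c:=r(0)\notin\mathfrak m.
\]
By \eqref{eq:pole}, the torsor $\sH'(a-t\ell,y,tb)$ is isomorphic to $h(a+tr/q)$ where $q\neq0$. The function $r/q$ is regular on $\pone\setminus\{q=0\}$ and vanishes at $\infty$. So the two torsors glue to a torsor on $\pone_{A[a,t]}$, which is the pullback of $h(a)$ over $y=\infty$ and over $t=0$. Replace $t$ by $q(0)t$. By \eqref{eq:pole}, the fiber at $y=0$ is then
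\[
h\big(a-tq(0)\ell(0)+tg(0)^Nb(0)\big)=h(a+ct).
\]
Specialize $a$ and $t$, and apply an automorphism of $\pone$ carrying $(\infty,0)$ to $(0,1)$. This is the required $\pone$-path, with contraction given by $t\mapsto\lambda t$.
\end{proof}

\subsubsection*{Elementary modifications}
Let $Y\subset\pone_A\setminus\{0\}$ be a closed subscheme that is finite \'etale over $A$. Let $Y^h$ be the henselization of $\pone_A\setminus\{0\}$ along $Y$, and put $Y^\circ=Y^h\setminus Y$. Since $Y$ is \'etale over $A$, there is a unique $A$-retraction $Y^h\to Y$.

Given an affine morphism $T\to\pone_A$, let $T^h$ be the corresponding henselization along the preimage of $Y$. A \emph{framing} of a torsor on $T$ is a section over $T^h$. By Nisnevich gluing, a framed torsor $Q$ is the same as a torsor away from $Y$ together with a section over $T^h\times_{Y^h}Y^\circ$. Multiplying this section by $e\in\cG(Y^\circ)$ gives a framed torsor $Q\cdot e$. This defines a right action, which commutes with pullback in $T$ and changes nothing away from $Y$. Elements of $\cG(Y^h)$ change only the framing.

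A cocharacter $\mu$ of $\cG$ defines smooth subgroups $U^\pm$ and a centralizer $L$, and $\Omega=U^-LU^+$ is open in $\cG$ \cite[Proposition 2.1.8]{CGP}. Write $E(B)$ for the subgroup of $\cG(B)$ generated by $U^\pm(B)$. The coordinate rings of $U^\pm$ are smooth and positively graded, so $U^\pm$ are vector bundles as pointed schemes. This has the following consequences.
\begin{enumerate}[label=(E\arabic*)]
\item The functor $E$ takes surjections of rings to surjections.
\item Every $e\in E(B)$ is the value at $\lambda=1$ of some $e_\lambda\in E(B[\lambda])$ with $e_0=1$.
\item If $B$ contains a field $\kappa$, every element of $E(B\otimes_\kappa\bar\kappa)$ is the value of an element of some $E(B[z_1,\dots,z_N])$ at a point of $\bar\kappa^N$.
\item If $\cG$ is a connected group over a perfect field, with maximal reductive quotient $\bar\cG$, then $E(B)$ maps onto the corresponding group $\bar E(B)$. Indeed, the maps $U^\pm\to\bar U^\pm$ are smooth and graded, so they have sections.
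\end{enumerate}
We call $\mu$ \emph{regular} if, in the reductive quotient of the identity component of each geometric fiber, its centralizer is a torus.

\begin{lem}\label{lem:normal}
If $A$ is semilocal and $\cG$ has connected fibers, then $\cG(A)=E(A)L(A)$. In particular, $\cG(A)$ normalizes $E(B)$ for every $A$-algebra $B$.
\end{lem}

\begin{proof}
Since $L(A)$ normalizes $E(A)$, their product is a subgroup containing $\Omega(A)$. So, given $g\in\cG(A)$, we need $e\in E(A)$ with $eg\in\Omega(A)$. By (E1) we may assume that $A$ is a field. Over a perfect field, $E(A)L(A)$ maps onto $\bar\cG(A)$ by \cite[XXVI, 5.2]{SGA3} and (E4), and $\Omega$ contains the unipotent radical \cite[Proposition 2.1.12]{CGP}. This proves the lemma in that case. The case of an infinite field follows from that of its algebraic closure, by (E3) and the openness of $\Omega$.
\end{proof}

\begin{lem}\label{lem:rigid}
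Let $\beta$ be a torsor on $\pone_A$. The points of $\Spec A$ over which the geometric fiber of $\beta$ is trivial form an open set. Over this open set, $\beta$ is pulled back from the base.
\end{lem}

\begin{proof}
The functor of sections of $\beta\to\pone_A$ is an affine $A$-scheme of finite presentation. It is smooth, because a section over a field has trivial normal bundle and $H^1(\pone,\O)=0$. Its image, which is the set in question, is thus open. Since $\cG(\pone_B)=\cG(B)$ for all $B$, the scheme of sections is a torsor over its image, and this torsor pulls back to $\beta$.
\end{proof}

The next proposition follows the method of Fedorov and Panin \cite{FP}, as developed in \cite{CF,BCS}. We give a proof because we need the modification itself.

\begin{prop}\label{prop:local}
Suppose $A$ is local, $\cG$ is eligible, $Y$ is nonempty, and $\cG_Y$ has a regular cocharacter $\mu$. If $\beta$ is a $\pone$-path starting at $\one$, then $\beta\cong\one\cdot e$ for some $e\in E(Y^\circ)$, compatibly with the trivializations at $y=0$.
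\end{prop}

\begin{proof}
A torsor under a finite \'etale group on a relative projective line is pulled back from the base. Hence $\beta$ and its contraction reduce to $\cG^0$, and we may assume that $\cG$ has connected fibers. By (T3) over the semilocal scheme $Y$, the restriction $\beta|_Y$ is trivial. So $\beta$ has a framing, which we fix.

Suppose first that $A=\kappa$ is a finite or algebraically closed field. We claim that $\beta\cdot e'$ is a trivial torsor for some $e'\in E(Y^\circ)$. Torsors on $\pone_\kappa$ under a split unipotent group are trivial, so by (E4) we may assume that $\cG$ is reductive. By (T2), $\beta$ is induced from $\O(1)$ by a cocharacter. The class of this cocharacter modulo coroots is constant in connected families \cite[Theorem 5.8]{Hoffmann}, so the contraction shows that it vanishes. Thus $\beta$ comes from a torsor $\gamma$, again induced from $\O(1)$, under the simply connected cover $\widetilde\cG$ of the derived group.

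The group $\widetilde\cG$ is quasi-split. Its points over any extension field are therefore generated by the unipotent radicals of any two opposite Borel subgroups \cite[Lemma 64]{SteinbergLectures}. Now $\gamma$ is glued from trivial torsors on $\pone\setminus\{0\}$ and $\Spec\O_{\pone,0}$ by an element of $\widetilde\cG(\kappa(y))$. Write this element as a product of such unipotent elements. Since $\pone\setminus Y$ is affine, each factor can be approximated at $0$ by an element defined on $\pone\setminus(Y\cup\{0\})$. It follows that $\gamma$ is trivial on $\pone\setminus Y$. So $\gamma$, with any framing, becomes trivial after modification by an element of $\widetilde\cG(Y^\circ)$. As $\O(Y^\circ)$ is a product of fields and $\mu$ is regular, the image of $\widetilde\cG(Y^\circ)$ in $\cG(Y^\circ)$ is $E(Y^\circ)$. This image is normal, so the choice of framing of $\beta$ does not matter, and the claim follows.

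The claim over an infinite field follows from the claim over its algebraic closure, by (E3) and Lemma~\ref{lem:rigid}. For a local ring $A$, apply the claim to the residue field and lift $e'$ by (E1). By Lemma~\ref{lem:rigid}, $\beta\cdot e'$ is pulled back from $A$, so its trivialization at $y=0$ extends to $\pone_A$. In this trivialization its framing is an element $g\in\cG(Y^h)$. Thus $\beta\cong\one\cdot ge'^{-1}$, which has the same underlying torsor as $\one\cdot ge'^{-1}g^{-1}$. Since $Y^h$ is semilocal, $ge'^{-1}g^{-1}\in E(Y^\circ)$ by Lemma~\ref{lem:normal}.
\end{proof}

For reductive groups, the first part of the next corollary is a case of the Horrocks-type theorem of \cite{CF}.

\begin{cor}\label{cor:horrocks}
Let $A$ be any ring, and let $\cG$ be an eligible $A$-group with a regular cocharacter.
\begin{enumerate}
\item Every $\pone$-path starting at $\one$ is trivial on $\aone_A$.
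\item If $h$ is a potentially trivial path and $h(0)$ is trivial, then $h(1)$ is trivial.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Proposition~\ref{prop:local} with $Y=\{\infty\}$ over each local ring, and then Lemma~\ref{lem:patching}(4). Part (2) follows from (1) and Proposition~\ref{prop:poles}.
\end{proof}

\subsection{Homotopy extension and representability}
We now fix $R$, $G$ and a topology $\tau$, in one of two situations:
\begin{enumerate}[label=(\alph*)]
\item $R$ is any ring, $G$ is reductive, and $\tau$ is $\Nis$ or $\et$;
\item $R$ is a field, $G$ is smooth and affine, and $\tau=\Nis$.
\end{enumerate}
Call a $G$-torsor on an affine $R$-scheme $X$ \emph{admissible} if it is $\tau$-locally trivial. For $\tau=\et$ this is no condition. For $\tau=\Nis$ it means that the torsor is trivial over every residue field of $X$, because $G$ is smooth (see \cite[Appendix A]{BH} for non-noetherian $X$). Let $\sT(X)$ be the nerve of the groupoid of admissible torsors. On $\Sm_R$, it is a model for $B_\tau G$ \cite[\S2.3]{AHWII}. Up to and including Theorem~\ref{thm:criterion}, we assume:
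\begin{equation}\tag{H}\label{H}
\text{every admissible path over a smooth affine $R$-scheme is potentially trivial.}
\end{equation}

\subsubsection*{Extending isomorphisms}
An \emph{arrangement} $(S,Z)$ is a smooth affine $R$-scheme $S$ with a closed subscheme $Z$ that is, locally on $S$, the preimage of a finite union of coordinate subspaces under a smooth morphism to some $\A^N_R$. Write $S\sqcup_ZS$ for the affine scheme obtained by gluing two copies of $S$ along $Z$. The next proof adapts Moore's argument that simplicial groups are Kan complexes; compare also \cite{Stavrova}.

\begin{lem}\label{lem:arrangement}
If $(S,Z)$ is an arrangement, then every admissible path over $Z$ or over $S\sqcup_ZS$ is potentially trivial.
\end{lem}

\begin{proof}
Away from $Z$ this is \eqref{H}, so we may replace $S$ by its strict henselization at a point of $Z$. Then $S$ is a strict henselization of an affine space over $R$, and $Z=Z_1\cup\dots\cup Z_m$ is a union of coordinate subspaces through the closed point. The coordinate projections induce $R$-retractions $r_i\colon S\to Z_i$ with $r_i(Z_j)\subset Z_j$.

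The map $G(S\times\aone)\to G(Z\times\aone)$ is surjective. Indeed, if $g$ is trivial over $Z_1,\dots,Z_{i-1}$, then $r_i^*(g|_{Z_i})$ is defined over $S$, is trivial over $Z_1,\dots,Z_{i-1}$, and agrees with $g$ over $Z_i$. Divide $g$ by it and continue.

By \eqref{H}, our path is trivial over each $Z_i$, or over each copy of $S$. In the second case it is glued by an element of $G(Z\times\aone)$. This element lifts, so the path is trivial. In the first case we induct on $m$, and apply the same argument to $Z_m\cap(Z_1\cup\dots\cup Z_{m-1})$, which is again a union of coordinate subspaces.
\end{proof}

If $P$ is an admissible torsor on $S$, twisting identifies $G$-torsors on $S$-schemes with torsors under $\cG=\Aut(P)$, and identifies $P$ with $\one$. Twisting preserves admissibility and potential triviality.

\begin{lem}\label{lem:isomorphisms}
Let $(S,Z)$ be an arrangement, and let $P$ be an admissible torsor on $S$ such that $\cG=\Aut(P)$ is eligible and has a regular cocharacter. Let $\sH$ and $\sK$ be admissible $\cG$-torsors on $S\times\A^n$, trivialized along $S\times0$. Then both are trivial. Moreover, every isomorphism between them over $Z\times\A^n$ that respects the trivializations along $Z\times0$ extends to $S\times\A^n$.
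\end{lem}

\begin{proof}
Such an isomorphism glues $\sH$ and $\sK$ to a torsor $Q$ on $(S\sqcup_ZS)\times\A^n$ that is trivial along the zero section. Scaling $\A^n$ gives a path from $\one$ to $Q$. This path is potentially trivial, by Lemma~\ref{lem:arrangement} for $(S\times\A^n,Z\times\A^n)$. So $Q$ is trivial by Corollary~\ref{cor:horrocks}(2). A section of $Q$ is a pair of sections of $\sH$ and $\sK$ that correspond over $Z\times\A^n$, and this pair defines the extension. The case $Z=\emptyset$ gives the first assertion.
\end{proof}

\subsubsection*{Extending torsors}
The next proposition is the main step. It makes no isotropy assumption.

\begin{prop}\label{prop:extension}
Let $(S,Z)$ be an arrangement, $P$ an admissible torsor on $S$, and $\beta$ a $\pone$-path over $Z$ starting at $P|_Z$. Then $\beta(1)$ extends to an admissible torsor on $S$.
\end{prop}

\begin{proof}
We work with torsors under $\cG=\Aut(P)$. Let $a=c_1t_1+\dots+c_nt_n$ be a linear form with coefficients in $\O(S)$. Put $T=S\times\A^n$ and $T_Z=Z\times\A^n$, and view $a$ as a morphism $T\to\aone_S$. Call $a$ \emph{good} if there are an admissible torsor $\sH$ on $T$, trivialized along $S\times0$, and an isomorphism $\sH|_{T_Z}\cong a^*\beta$ that respects the trivializations along $Z\times0$. The form with $n=0$ is good.

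We will show that every $z\in Z$ has a principal open neighborhood $S_c$ with the following property: if $a$ is good, then so is $a+c^Nt_{n+1}$ for some $N$. Finitely many of the $S_c$ cover $Z$, so we obtain a good form whose coefficients generate the unit ideal of $\O(Z)$. Specializing the $t_i$ so that $a=1$ on $Z$ then proves the proposition.

\medskip\noindent\emph{Choice of $c$.}
Over $\O_{S,z}$, the group $\cG$ is eligible and acquires a regular cocharacter on a finite \'etale cover $Y$. In situation (a), this holds because a finite \'etale cover splits the derived group \cite[XXIV, 4.1.5--4.1.6]{SGA3}. In situation (b), $P$ is trivial near $z$ by (T1), and we split a maximal torus of $G$. If $\kappa(z)$ is finite, we further base change $Y$ along an unramified local extension of large prime degree. Then $\O(Y)$ is generated by a unit $y_0$, which embeds $Y$ in $\aone\setminus\{0\}$.

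Apply Proposition~\ref{prop:local} over $\O_{Z,z}$, lift the resulting element by (E1), and spread out. We obtain $c$ such that, over $S_c$, the group $\cG$ is eligible, $Y$ and the cocharacter are defined, and there is $e\in E(Y^\circ)$ with $\beta\cong\one\cdot e$ over $Z_c$, compatibly at $y=0$. Choose $e_\lambda$ as in (E2). None of these choices depends on $a$.

Let $a$ be good, with torsor $\sH$. It suffices to construct, over $S_c$, an admissible torsor $\sH^+$ on $T\times\aone_y$ with compatible isomorphisms
\begin{equation}\label{eq:goal}
\sH^+|_{y=a}\cong\sH,\qquad \sH^+|_{T_Z\times\aone}\cong y^*\beta.
\end{equation}
Indeed, after dilating the variable $t_{n+1}=y-a$ by a power of $c$, Lemma~\ref{lem:patching}(2) and (3) extend these data over $S$. After one more dilation, the extension is pulled back from $\sH$ over $\{c=0\}$, so it is admissible. We may therefore replace $S$ by $S_c$.

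We will undo the modification $e$ along $D=a^{-1}(Y)\subset T$, and then redo it with the free variable $y$ in place of $a$. Modifications preserve admissibility, since at each point the new torsor is either unchanged or framed. Put $T_Y=T\times_SY$. The morphism $a\colon D\to Y$ identifies $D$ with the closed subscheme $\{a=y_0\}$ of $T_Y$.

\medskip\noindent\emph{Step 1: framing $\sH$.}
Let $\sK=a^*(\one\cdot e)$, a framed torsor on $T$. We have an isomorphism $\sH\cong\sK$ over $T_Z$ that respects the trivializations along $Z\times0$. By Lemma~\ref{lem:isomorphisms} for the arrangement $(Y,Y\times_SZ)$, its pullback to $Y$ extends to an isomorphism $\psi\colon\sH\cong\sK$ over $T_Y$, and both torsors are trivial over $T_Y$. The composite $T^h\to Y^h\to Y$ lifts $T^h\to T$ to $T_Y$. So $\psi$ transports the framing of $\sK$ to a framing of $\sH$, and the given isomorphism over $T_Z$ respects these framings.

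\medskip\noindent\emph{Step 2: undoing the modification.}
Put $\sH'=\sH\cdot e^{-1}$. Since $\sK\cdot e^{-1}=\one$, the torsor $\sH'$ has a section $\sigma_Z$ over $T_Z$ that induces its framing there. We claim that $\sH'$ has a section $\sigma$ over $T_Y$ that equals $\sigma_Z$ on $T_Z\times_SY$ and equals the framing on $D$.

Let $T_1=(T_Z\times_SY)\cup D\subset T_Y$. Because $y_0$ is a unit, some coefficient of $a$ is invertible at each point of $D$. Hence $(T_Y,T_1)$ is an arrangement. Consider the pullbacks of $\sH\cdot e_\lambda^{-1}$ and $\sK\cdot e_\lambda^{-1}$ to $T_Y\times\aone_\lambda$. They are isomorphic over $T_Z\times_SY$ by Step 1, and over $D$ through their framings. These isomorphisms agree on the intersection, so they glue over $T_1\times\aone_\lambda$. At $\lambda=0$, both torsors are trivial and the glued isomorphism is the restriction of $\psi$. Lemma~\ref{lem:isomorphisms} therefore extends it to $T_Y\times\aone_\lambda$. Its value at $\lambda=1$ gives $\sigma$.

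\medskip\noindent\emph{Step 3: redoing the modification.}
Map $T\times\aone$ to $\aone_S$ by $y$, so that the preimage of $Y$ is $T_Y$. Let
\[
\Gamma=\{y=a\}\cup(T_Z\times\aone)\subset T\times\aone.
\]
The framing of $\sH'$ and the section $\sigma_Z$ glue to a framing of $\sH'\times\aone$ over $\Gamma$. If $I$ is the ideal of $Z$, then $\Gamma$ has ideal $(y-a)I$. The function $y_0-a$ has unit constant term, so it is a nonzerodivisor modulo $I$, and $T_1$ has ideal $(y_0-a)I$. Thus $\Gamma\cap T_Y=T_1$, and on this intersection the framing agrees with $\sigma$. Together they give a section over a closed subscheme of $(T\times\aone)^h$ containing $T_Y$. This closed subscheme still defines a henselian pair, and our torsor is smooth and affine. So the section lifts to a framing of $\sH'\times\aone$.

Put $\sH^+=(\sH'\times\aone)\cdot e$. Its restriction to $\{y=a\}$ is $\sH'\cdot e=\sH$, and its restriction to $T_Z\times\aone$ is $y^*(\one\cdot e)\cong y^*\beta$. On the intersection, these identifications give back the original isomorphism $\sH|_{T_Z}\cong a^*\beta$. This is \eqref{eq:goal}.
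\end{proof}

A map $\mathscr X\to\mathscr Y$ of simplicial spaces is a \emph{Kan fibration} if
\[
\mathscr X_n\longrightarrow\mathscr Y_n\times^h_{\mathscr Y(\Lambda^n_i)}\mathscr X(\Lambda^n_i)
\]
is surjective on $\pi_0$ for all $n\geq1$ and all $i$. Here the value on a horn is the homotopy limit over its simplices. Geometric realization preserves homotopy pullbacks along Kan fibrations \cite[Corollary 6.7]{MG}. For a related strategy for concordance of sheaves on manifolds, see \cite{BBP}.

\begin{thm}\label{thm:kan}
For every closed immersion $W\subset S$ of smooth affine $R$-schemes, the map $\sT(S\times\Delta^\bullet)\to\sT(W\times\Delta^\bullet)$ is a Kan fibration.
\end{thm}

\begin{proof}
Identify $\Delta^n$ with $\A^n$ so that the given horn is $\Lambda=\{t_1\cdots t_n=0\}$. Put $Z=(W\times\A^n)\cup(S\times\Lambda)$. By Lemma~\ref{lem:patching}(1), we must show that every admissible torsor $Q$ on $Z$ extends to an admissible torsor on $S\times\A^n$.

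The pair $(S\times\A^n,Z)$ is an arrangement, and scaling $\A^n$ preserves $Z$. Scaling thus gives an admissible path over $Z$ from $P|_Z$ to $Q$, where $P$ is the pullback of $Q|_{S\times0}$ to $S\times\A^n$. By Lemma~\ref{lem:arrangement} and Proposition~\ref{prop:poles}, there is a chain of $\pone$-paths from $P|_Z$ to $Q$. Apply Proposition~\ref{prop:extension} to each of them in turn.
\end{proof}

\subsubsection*{Representability results}

\begin{thm}\label{thm:criterion}
In situation (a) or (b), assume \eqref{H}. Then $B_\tau G$ is $\aone$-naive. For every smooth affine $R$-scheme $X$, concordance is an equivalence relation and $H^1_\tau(X,G)/\!\sim\ \cong[X,B_\tau G]_{\aone}$.
\end{thm}

\begin{proof}
Theorem~\ref{thm:kan} with $W=\emptyset$ shows that concordance is transitive. Its classes therefore form $\pi_0(\Sing\sT(X))$. By \cite[Proposition 2.1.3]{AHWII}, it remains to prove affine Nisnevich excision \cite[\S2.1]{AHW} for $\Sing\sT$. So let $A$ be a smooth $R$-algebra, $f\in A$, and $A\to B$ an \'etale map with $A/f\cong B/f$. We must show that
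\begin{equation}\label{eq:excision}
\Sing\sT(A)\simeq\Sing\sT(A_f)\times^h_{\Sing\sT(B_f)}\Sing\sT(B).
\end{equation}

We use N\'eron dilatations to replace this square by a Milnor square. Let $b_0\in B^m$ be a tuple generating the $A$-algebra $B$. Recursively write $b_j=\alpha_j+fb_{j+1}$ with $\alpha_j\in A^m$ and $b_{j+1}\in B^m$. Let $C_j=A[x_j]$ be a polynomial ring on an $m$-tuple of variables. Map it to $B$ by $x_j\mapsto b_j$, and to $C_{j+1}$ by $x_j\mapsto\alpha_j+fx_{j+1}$. The colimit $C=\colim C_j$ surjects onto $B$, and satisfies $C_f=A_f[x_0]$ and $C/f=A/f$.

Since $C$ and $B$ are flat over $A$, the kernel $J$ of $C\to B$ is flat and $J/fJ=0$. The kernel of $f$ on $J$ is then $\operatorname{Ann}_A(f)\otimes_AJ=0$. So $f$ acts invertibly on $J$, and $C=A_f[x_0]\times_{B_f}B$. Lemma~\ref{lem:patching}(1) now gives, for each $n$,
\[
\colim_j\sT(C_j[\Delta^n])\simeq\sT(A_f[x_0][\Delta^n])\times^h_{\sT(B_f[\Delta^n])}\sT(B[\Delta^n]).
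\]
To see that the admissibility conditions match, note that $C_j\to C_{j+1}/f$ factors through $B$. Hence a torsor at stage $j$ that is admissible over $A_f[x_0]$ and over $B$ is admissible at stage $j+1$.

The map $A_f[x_0]\to B_f$ is a surjection of smooth $R$-algebras. By Theorem~\ref{thm:kan}, the homotopy pullback is preserved by realization. Since $\Sing\sT$ is $\aone$-invariant, this gives \eqref{eq:excision}.
\end{proof}

It remains to verify \eqref{H}.

\begin{prop}\label{prop:reductive}
Let $R$ and $G$ be as in Theorem~\ref{thmintro:main}(2). Then \eqref{H} holds for $\tau=\Nis$. It holds for $\tau=\et$ provided that $H^1_{\et}(K(t),G)$ is trivial for every separably closed field $K$ lying over a generic point of $\Spec R$.
\end{prop}

\begin{proof}
Let $h$ be an admissible path over a smooth affine $R$-scheme, and let $O$ be a strict henselization of that scheme. Then $O$ is a domain that is ind-smooth over a valuation ring, $G_O$ is split, and $h(0)$ is trivial over $O$. Let $K$ be a separable closure of the fraction field of $O$. For a split group over such a domain, a torsor over $O[t]$ is trivial if it is trivial at $t=0$ and over $K[t]$ \cite[Theorem 1.12]{GL}. In both cases $h$ is trivial over $K(t)$. So $h_K$ reduces to a split Borel subgroup over $K[t]$, and is trivial.
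\end{proof}

\begin{prop}\label{prop:field}
Condition \eqref{H} holds in situation (b).
\end{prop}

\begin{proof}
We may assume that the field $R$ is separably closed, so that $G$ has a regular cocharacter. Let $h$ be an admissible path over a connected smooth affine scheme $X$ with function field $K$, and let $x\in X$ be a closed point. We show that $h$ is trivial over a neighborhood of $x$, by the method of \cite{AHWIII}. By (T1), we may assume that $h(0)$ is trivialized.

Being generically trivial, $h_K$ extends to a torsor on $\pone_K$ that is trivial at $\infty$. Let $U$ be the largest split unipotent normal subgroup of $G^0_K$, which is normal in $G_K$. By (T2) for $G_K/U$, the torsor $h_K$ reduces to $U$ over $K[t]$, so it is trivial. Thus $h$ has a section over $X_f\times\aone$ for some $f\neq0$. We normalize it to agree with the trivialization of $h(0)$, and we may assume $f(x)=0$.

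After shrinking $X$, Gabber's presentation lemma \cite[Theorem 2.1]{AHWIII} gives a smooth affine $V$ and an \'etale map $\Phi\colon X\to\aone_V$ with the following property: $X$ is a Nisnevich neighborhood of a closed subscheme $Z$, finite over $V$, whose preimage is $\{f=0\}$. Glue $h$ to the trivial torsor away from $Z$. This gives a torsor $\beta$ on $\pone\times V\times\aone_t$ that is trivial over $y=\infty$ and over $t=0$.

Choose $c\in\{0,1\}$ with $y(\Phi(x))\neq c$. After a change of coordinate carrying $(\infty,c)$ to $(0,\infty)$, the torsor $\beta$ is a $\pone$-path over $V\times\aone_t$, with contraction $t\mapsto\lambda t$. By Corollary~\ref{cor:horrocks}(1), $\beta$ is trivial away from the original section $y=c$. Hence $h=\Phi^*\beta$ is trivial over a neighborhood of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:main}]
In case (1), $G$ has the same sections on $\Sm_R$ as its largest smooth subgroup \cite[Lemma C.4.1]{CGP}, so we may assume that $G$ is smooth. The map $BG\to B_{\Nis}G$ is a Nisnevich local equivalence. Now combine Theorem~\ref{thm:criterion} with Propositions~\ref{prop:reductive} and~\ref{prop:field}.
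\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:etale}]
By Theorem~\ref{thm:criterion}, it suffices to check the condition in Proposition~\ref{prop:reductive}. The group $G_K$ is split, so a torsor over $K(t)$ comes from a torsor under some maximal torus of $G_{K(t)}$ \cite[Theorem 11.1]{Steinberg}, \cite[8.6]{BoS}. That torus splits over a Galois extension whose group embeds in the Weyl group, so the class is killed by the order of the Weyl group. By Tsen's theorem, the class also dies over the purely inseparable extension $\bar K(t)$. It is therefore killed by a power of the characteristic exponent, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:homogeneous}]
By hypothesis, $G/H$ is the homotopy fiber of $B_{\Nis}H\to B_{\Nis}G$. For $X$ smooth and affine, the map $*\to B_{\Nis}G(X\times\Delta^\bullet)$ is a Kan fibration. Indeed, a torsor that is trivial on a horn is trivial by \cite[Theorem 2.4]{AHWIII}, and the given trivialization extends because $G(X\times\Delta^\bullet)$ is a Kan complex. So $\Sing$ preserves the fiber sequence on smooth affine schemes. By Theorem~\ref{thmintro:main}, $\Sing(G/H)$ then satisfies affine Nisnevich excision. For parabolic $H$, local sections exist by \cite[XXVI, 5.2]{SGA3}.
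\end{proof}

\subsection{\'Etale torsors in positive characteristic}
We now prove Theorem~\ref{thmintro:counterexample}. Put $G=\PU_n$. For separably closed $K\supset k$, we have $G_K=\PGL_n$, and the Brauer group of $K(t)$ is $p$-primary by Tsen's theorem. If $p\nmid n$, then $B_{\et}G$ is $\aone$-naive by Proposition~\ref{prop:reductive} and Theorem~\ref{thm:criterion}. From now on assume $p\mid n$.

Over a $k$-algebra $A$, a $G$-torsor is an Azumaya algebra of degree $n$ over $A\otimes_kk'$ with a unitary involution $\sigma$. Over a field in which $k'$ does not embed, we call the torsor \emph{anisotropic} if $\sigma(w)w\neq0$ for all $w\neq0$. We will construct a torsor that is rigid under concordance, but whose ramification along a divisor can be removed by a concordance on a Nisnevich neighborhood. This uses the existence of nonconstant Azumaya algebras on the affine line over an imperfect field, observed in \cite{KOS}.

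\subsubsection*{Rigidity of anisotropic torsors}

\begin{lem}\label{lem:anisotropic}
Let $K/k$ be a field extension in which $k'$ does not embed, and let $h$ be a path over $K$. If $h(0)$ is anisotropic over the perfect closure $K^{\mathrm{perf}}$, then $h$ is pulled back from $K$.
\end{lem}

\begin{proof}
The path $h$ is trivial over $\bar K$. By the theorem of Raghunathan and Ramanathan \cite{RR}, a path under a reductive group that is trivial over a separable closure is constant. So $h$ is constant over $K^{\mathrm{perf}}$, and hence over a finite purely inseparable extension $L/K$. By induction we may assume that $L=K(\alpha)$ has degree $p$.

Let $(\mathcal B,\sigma)$ be the algebra of $h(0)_L$. Identify the algebra of $h_L$ with $\mathcal B[t]$, by an isomorphism that respects the involutions and is the identity at $t=0$. The $K$-structures $h$ and $h(0)$ extend $d/d\alpha$ to derivations $\partial$ and $\partial_0$ of $\mathcal B[t]$. Both commute with $\sigma$ and have zero $p$-th power. Their difference is linear over the center and vanishes at $t=0$, so
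\[
\partial=\partial_0+\sum_{i=1}^dt^i\ad(w_i),\qquad w_i\in\mathcal B.
\]
The coefficient of $t^{pd}$ in $\partial^p$ is $\ad(w_d^p)$, so $w_d^p$ is central. Over $K^{\mathrm{perf}}$ we can subtract a scalar from $w_d$ to get a nilpotent element $w$. Since $\ad(w)$ commutes with $\sigma$, the sum $w+\sigma(w)$ is central. Then $w$ and $\sigma(w)$ are commuting nilpotent elements, so their sum is zero. If $w\neq0$, its highest nonzero power $w^j$ satisfies $\sigma(w^j)w^j=\pm w^{2j}=0$, contradicting anisotropy. Thus $\ad(w_d)=0$, and by descending induction $\partial=\partial_0$. Taking kernels shows that $h$ is the pullback of $h(0)$.
\end{proof}

\subsubsection*{The counterexample}
Write $k'=k(\epsilon)$ with $\epsilon^2\in k$. The Weyl algebra
\[
\mathcal W=k'\langle x,y\rangle/(yx-xy-\epsilon)
\]
is Azumaya of degree $p$ over $k'[u,v]$, where $u=x^p$ and $v=y^p$. It has a unitary involution fixing $x$ and $y$. Conjugate transposition extends this to a unitary involution $*$ of $M_{n/p}(\mathcal W)$. The $*$-symmetric elements form a free $k[u,v]$-module of rank $n^2$. Let $b$ be the generic symmetric element, with coordinates $b_1,\dots,b_{n^2}$.

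Put $A_0=k[z,v,b_1,\dots,b_{n^2}]$ and $f=z^2-\epsilon^2$, and substitute $u=1/f$. The reduced norm of $b$ is a power of $f$ times an element $\nu\in A_0$ prime to $f$. Put $A=A_0[1/\nu]$, $X=\Spec A$ and $K=k(X)$. The involution $\sigma(w)=b^{-1}w^*b$ defines a $G$-torsor $P$ on $X_f$.

\begin{prop}\label{prop:example}
The torsor $P$ has the following properties.
\begin{enumerate}
\item It is anisotropic over $K^{\mathrm{perf}}$.
\item Its generic fiber does not extend to a torsor on $X$.
\item Its class in $[X_f,B_{\et}G]_{\aone}$ extends to a class in $[X,B_{\et}G]_{\aone}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Along $v=0$, the algebra $\mathcal W$ is split by its action on $k'(z)[x]/(x^p-u)$, with $y$ acting as $\epsilon\,d/dx$. At the generic point of this divisor, $\sigma$ is therefore adjoint to the generic hermitian form of rank $n$. That form diagonalizes with independent variables as entries, so it is anisotropic. It stays anisotropic over the perfect closure, by Springer's theorem on extensions of odd degree. A nonzero solution of $\sigma(w)w=0$ over $K^{\mathrm{perf}}$ could be scaled to be primitive for the $v$-adic valuation and then reduced. So there is no such solution.

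(2) Let $O$ be the strict henselization of $A_{(f)}$, with residue field $\kappa$, and fix an embedding $k'\subset O$. It suffices to show that $\mathcal W$ becomes a division algebra over the fraction field of $O$. The element $\pi=x^{-1}$ satisfies $\pi^p=f$ and $y\pi-\pi y=-\epsilon\pi^2$. So the elements $\pi^iy^j$, for $0\leq i,j<p$, form a basis of an $O$-order $\mathcal M$ with $\pi\mathcal M=\mathcal M\pi$. The quotient $\mathcal M/\pi=\kappa[y]/(y^p-v)$ is a field, because $\kappa$ is a separable closure of $k'(v,b_1,\dots,b_{n^2})$. Hence $\mathcal M$ has no zero divisors.

(3) The \'etale $A$-algebra $B=(A\otimes_kk')[1/(z+\epsilon)]$ satisfies $B/f=A/f$. Over $B$ we have $G=\PGL_n$, and $P|_{B_f}$ is the torsor of the Azumaya algebra $M_{n/p}(\mathcal W)$ at $u=1/f$. Setting $u=t/f$ gives a concordance from this torsor to the one at $u=0$, which is defined over $B$. Nisnevich excision for the motivic localization of $B_{\et}G$ now gives the required class.
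\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmintro:counterexample}]
Suppose the map in the theorem were bijective for both $X$ and $X_f$. By Proposition~\ref{prop:example}(3), there would be a torsor $Q$ on $X$ and a chain of concordances from $P$ to $Q|_{X_f}$. By Proposition~\ref{prop:example}(1) and Lemma~\ref{lem:anisotropic}, each concordance in the chain is constant over $K$. Thus $Q_K\cong P_K$, contradicting Proposition~\ref{prop:example}(2).
\end{proof}

\end{document}
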